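\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\BC{\mathbf{C}}
\newcommand\CS{\mathcal{S}}
\newcommand\CV{\mathcal{V}}
\newcommand\CE{\mathcal{E}}
\newcommand\CF{\mathcal{F}}
\newcommand\CH{\mathcal{H}}
\newcommand\CR{\mathcal{R}}
\newcommand\CU{\mathcal{U}}
\newcommand\spt{\textnormal{spt}}
\newcommand\reg{\textnormal{reg}}
\newcommand\sing{\textnormal{sing}}
\newcommand\ext{\mathrm{d}}
\newcommand\one{\mathbf{1}}
\renewcommand\div{\textnormal{div}}
\renewcommand\phi{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable varifolds with prescribed boundary]{Boundary Regularity and Compactness for Stable Codimension One Integral Varifolds}
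\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Schoen--Simon--Wickramasekera regularity and compactness theory for stable minimal hypersurfaces to a prescribed smooth boundary, in all dimensions and with no convexity assumption. We show that an oriented stable hypersurface with multiplicity one boundary and no classical singularities is, near every boundary point, the sum of one smooth hypersurface-with-boundary and a multiple of one smooth hypersurface without boundary. This structure is preserved under varifold limits. No a priori bound on the size of the singular set is needed, and the Hardt--Simon theorem for area-minimisers is a special case. Allowing classical singularities along the boundary, we also prove that boundary tangent cones are unique.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}\label{sec:intro}

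How a minimal hypersurface meets a prescribed smooth boundary $\Gamma$ is a basic question in the regularity theory of the area functional. W.~Allard (\cite{All75}) proved that a stationary integral varifold is smooth near boundary points of density $1/2$. At higher density several sheets arrive at the same point of $\Gamma$, and stationarity says very little about how they interact. For area-minimising integral currents of codimension one the question was settled by R.~Hardt and L.~Simon (\cite{HS}; see \cite{Ste} for Riemannian manifolds), who showed that there are no boundary singularities in any dimension.

In the interior, the minimising property is known to be unnecessary. R.~Schoen and L.~Simon (\cite{SS}) proved regularity and compactness theorems for stable hypersurfaces with a small singular set. N.~Wickramasekera (\cite{Wic}) replaced the smallness assumption by the absence of \textit{classical singularities}, i.e.\ of points near which the support consists of three or more $C^{1,\alpha}$ hypersurfaces-with-boundary meeting only along a common boundary. Theories of Schoen--Simon type have recently been obtained at a free boundary (\cite{BLPS}) and at a capillary boundary (\cite{WZ}).

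At a prescribed boundary, the closest result we know is the compactness theorem of C.~De~Lellis and J.~Ramic (\cite{DLR}; see also \cite{Mon}), which rests on a curvature estimate of B.~White. There $\Gamma$ lies on a convex barrier, so that the hypersurfaces are confined to a wedge of angle less than $\pi$ and just one sheet reaches $\Gamma$. Without a barrier there is no curvature estimate: half of Enneper's surface is area-minimising, is bounded by a line, and blows down to three half-planes (\cite{Whi}; see \cite{Per} for a classification in $\R^3$). There are two further difficulties. \textit{Every} union of half-hyperplanes with a common boundary is stationary and stable relative to that boundary, so no such cone is excluded as a limit by the first or second variation of the cone itself. Also, two sheets may join and leave $\Gamma$ over an unknown open set, creating \textit{density gaps}.

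In the present work we prove the regularity and compactness theorems at an arbitrary smooth boundary. Our starting point is an idea which P.~Minter (\cite{Min}) used at interior points of density $Q+1/2$. A loop about the axis of the cone meets an odd number of sheets, and this parity can rule out density gaps without any bound on the size of the set where the structure is unknown. Along a multiplicity one boundary, every point has this parity.

Let $n\geq2$, write $X=(x,y)\in\R^2\times\R^{n-1}$, and let $\Gamma:=\{x=0\}$. Let $U$ be an open ball centred on $\Gamma$, or $\R^{n+1}$, and let $g$ be a smooth metric on $U$. Locally, every smooth codimension two submanifold of a Riemannian manifold takes this form. We write $\reg(V)$ for the set of points of $\spt\|V\|\setminus\Gamma$ near which $\spt\|V\|$ is a smooth embedded hypersurface, and $\sing(V)$ for the rest of $\spt\|V\|\setminus\Gamma$.

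A \textit{standard cone} is a varifold $|H|+Q|P|$, where $H$ is a half-hyperplane bounded by $\Gamma$, $P$ is a hyperplane containing $\Gamma$, and $Q\geq0$ is an integer. We call $p\in\Gamma$ a \textit{classical boundary point} of $V$ if, near $p$, $V$ is a finite sum of smooth embedded hypersurfaces-with-boundary, each with boundary $\Gamma$. Such a point is a \textit{classical boundary singularity} if its tangent cone is not standard.

\textbf{Definition:} Let $\CS=\CS(U,g)$ be the class of integral $n$-varifolds $V$ in $U$ such that:
\begin{enumerate}
\item[$(\CS1)$] in $U\setminus\Gamma$, $V$ is stationary, has no classical singularities, and is stable, i.e.
$$\int(|A|^2+\textnormal{Ric}(\nu,\nu))\zeta^2\ \ext\|V\|\leq\int|\nabla\zeta|^2\ \ext\|V\|\qquad\text{for all }\zeta\in C^1_c(\reg(V));$$
\item[$(\CS2)$] every loop in $\reg(V)$ has linking number zero with $\Gamma$;
\item[$(\CS3)$] if a smooth loop in $U\setminus(\Gamma\cup\sing(V))$ is transverse to $\reg(V)$, then the number of its intersections with $V$, counted with multiplicity, has the parity of its linking number with $\Gamma$;
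\item[$(\CS4)$] $V$ has no classical boundary singularities.
\end{enumerate}

Conditions $(\CS2)$ and $(\CS3)$ hold whenever $V=|T|$ obeys $(\CS1)$ and $T$ is an integral current with $\partial T=\llbracket\Gamma\rrbracket$. Indeed, the linking number of a loop is then its intersection number with $T$, and a loop in $\reg(V)$ can be pushed off $\spt\,T$ using the orientation. Condition $(\CS4)$ only concerns points near which $V$ is already known to consist of smooth pieces.

Our main results are the following.

\begin{thmx}[Regularity]\label{thm:A}
Let $V\in\CS(U,g)$ and $p\in\Gamma\cap U$. Then $\Theta_V(p)=Q+1/2$ for an integer $Q\geq0$, and in a neighbourhood of $p$
\begin{equation}\label{E:regular}
V=|M|+Q|S|,
\end{equation}
where $M$ is a smooth embedded minimal hypersurface with boundary $\Gamma$, and $S$ is a smooth embedded minimal hypersurface without boundary passing through $p$. If $Q\geq1$, then either $M\subset S$, or $M$ is transverse to $S$ and $M\cap S\subset\Gamma$.
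\end{thmx}

We say that $V$ is \textit{regular at $p$} when \eqref{E:regular} holds near $p$.

\begin{thmx}[Compactness]\label{thm:B}
Let $g_j\to g$ locally smoothly, and let $V_j\in\CS(U,g_j)$ have locally bounded mass. Then a subsequence converges to some $V\in\CS(U,g)$. In particular, $V$ is regular at every point of $\Gamma\cap U$.

The last conclusion also holds for every varifold limit of smooth, oriented, properly embedded $g_j$-minimal hypersurfaces with boundary $\Gamma$ and uniformly bounded Morse index.
\end{thmx}

\textbf{Remark:} Three half-hyperplanes can always be oriented to have total boundary $\llbracket\Gamma\rrbracket$, so $(\CS4)$ is necessary. Some orientability is needed, since White's cone over a M\"obius band is area-minimising mod $2$ (\cite{GP}). Both alternatives in Theorem \ref{thm:A} occur in limits of smooth embedded stable hypersurfaces. The first arises by blowing down half of Enneper's surface. The second arises from a half-hyperplane and a disjoint hyperplane approaching its boundary.\hfill$\blacktriangle$

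\textbf{Remark:} If $T$ is area-minimising and $\partial T=\llbracket\Gamma\rrbracket$, then $|T|\in\CS$. Indeed, in the cross-section of a minimising union of half-hyperplanes, every incoming ray is opposite to every outgoing ray. This gives $(\CS4)$ and also excludes the transverse alternative. Thus Theorem \ref{thm:A} contains the theorems of \cite{HS, Ste} for smooth boundaries.\hfill$\blacktriangle$

Our third result needs neither $(\CS3)$ nor $(\CS4)$. It therefore applies to stable currents with any non-zero boundary multiplicity.

\begin{thmx}[Uniqueness of tangent cones]\label{thm:C}
Let $V$ obey $(\CS1)$ and $(\CS2)$, and let $p\in\Gamma\cap\spt\|V\|$. Then $V$ has a unique tangent cone at $p$, of the form $\sum_iq_i|H_i|$ for distinct half-hyperplanes $H_i$ bounded by $\Gamma$. Moreover, for each $q$, the part of $V$ with multiplicity $q$ has tangent cone $q\sum_{i:\,q_i=q}|H_i|$ at $p$.
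\end{thmx}

\subsection{Overview of Paper}
Section \ref{sec:prelim} collects known results. In Section \ref{sec:classes} we divide the possible tangent cones into three \textit{levels}. In Section \ref{sec:gaps} we prove Theorem \ref{thm:C} and combine it with parity to rule out density gaps when the tangent cone lies in a hyperplane. This is the case which \cite{HS} treats by excess decay, using the minimising property. In Section \ref{sec:separation} we show that, near any other cone, the varifold separates into pieces. This rests on a Liouville theorem, proved in Section \ref{sec:liouville}. Section \ref{sec:proofs} completes the proofs by induction on the density, as in \cite{Wic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation and Definitions}
We follow the language of \cite{Sim}. Let $(r,\theta)$ be polar coordinates for $x=(x_1,x_2)$. The operators $\nabla,\div,\Delta$ are those of $\reg(V)$ with the metric induced by $g$. From now on, balls, angles and the unit normal $\nu$ are Euclidean. We identify $(\R^{n+1},g(p))$ with Euclidean space by a linear map preserving $\Gamma$ when discussing tangent cones at $p$.

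Set $\beta:=r|\nabla\theta|$. This is comparable to the angle between $T_XV$ and the hyperplane containing $X$ and $\Gamma$. Minimality gives $\Delta x=O(1)$, and hence
\begin{equation}\label{E:theta}
\div(r^2\nabla\theta)=O(r),\qquad\Delta(rf(\theta))=(f''+f)\frac{\beta^2}{r}+O(|f|+|f'|).
\end{equation}
The error terms vanish when $g$ is Euclidean. Condition $(\CS2)$ says that $\theta$ has a continuous real-valued branch on $\reg(V)$.

An \textit{open book} is a varifold $\BC=\sum_iq_i|H_i|$, where $H_i=\{t\mathbf{w}_i:t>0\}\times\R^{n-1}$ for finitely many distinct unit vectors $\mathbf{w}_i\in\R^2$, called its \textit{rays}, and the $q_i$ are positive integers. It has $\sum_iq_i=2\Theta_\BC(0)$ \textit{sheets}.

\subsection{Known Regularity Results}

\begin{theorem}[\cite{SS}, \cite{Wic}]\label{thm:int}
If $V$ obeys $(\CS1)$, then $\dim_\CH\sing(V)\leq n-7$. Suppose $V_j$ obey $(\CS1)$ for metrics $g_j\to g$ and have locally bounded mass. Then a subsequence converges in $U\setminus\Gamma$ to an integral varifold $V$ obeying $(\CS1)$, and the supports converge locally in Hausdorff distance there. Near each point of $\reg(V)$, $V_j$ is a sum of smooth graphs which converge smoothly.
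\end{theorem}

In particular $\sing(V)$ has zero capacity and $|A|\in L^2_{\text{loc}}$ away from $\Gamma$. We therefore ignore $\sing(V)$ when integrating locally bounded $W^{1,2}_{\text{loc}}$ functions by parts. The multiplicity is constant on each component of $\reg(V)$, and every union of components again obeys $(\CS1)$.

\begin{theorem}[\cite{All72}, \cite{All75}]\label{thm:allard}
Let $V$ be an integral varifold in $U$ which is stationary in $U\setminus\Gamma$, and let $p\in\Gamma\cap\spt\|V\|$.
\begin{enumerate}
\item[(i)] $\delta V$ vanishes on vector fields tangent to $\Gamma$. Hence the monotonicity formula holds at $p$ as it does in the interior, $\Theta_V(p)>0$, and tangent cones exist. If $p=0$ and $g(0)$ is Euclidean, then $|X\cdot\nu|^2|X|^{-n-2}$ is $\|V\|$-integrable near $0$.
\item[(ii)] If $\Theta_V(p)=1/2$, then near $p$, $V$ is a smooth multiplicity one hypersurface with boundary $\Gamma$.
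\item[(iii)] If $V$ is stationary in $U$ and $\Theta_V(p)=1$, then $V$ is a smooth multiplicity one hypersurface near $p$.
\end{enumerate}
\end{theorem}

Monotonicity gives, with $C$ depending only on $g$ and a local mass bound,
\begin{equation}\label{E:tube}
\|V\|(B_\rho(X)\cap\{r\leq t\})\leq C\rho^{n-1}\min\{\rho,t\}.
\end{equation}
Thus limits carry no mass on $\Gamma$. Cutting off near $\Gamma$ and using \eqref{E:tube} also shows that $\delta V$ has locally bounded density with respect to $\CH^{n-1}$ on $\Gamma$.

\subsection{Limits and Tangent Cones}

\begin{lemma}\label{lem:limits}
Each of $(\CS2)$ and $(\CS3)$ is preserved by the convergence in Theorem \ref{thm:int}.
\end{lemma}

\begin{proof}
Near a loop in $\reg(V)$, $\reg(V_j)$ is a finite cover of $\reg(V)$. So a non-zero multiple of the loop is homotopic in $U\setminus\Gamma$ to a loop in $\reg(V_j)$, which gives $(\CS2)$. A loop as in $(\CS3)$ meets $V_j$ and $V$ the same number of times once $j$ is large.
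\end{proof}

The use of $\theta$ in the next lemma goes back to \cite{HS}.

\begin{lemma}\label{lem:cones}
A non-zero Euclidean cone with vertex on $\Gamma$ which obeys $(\CS1)$ and $(\CS2)$ is an open book. If it also obeys $(\CS3)$, its number of sheets is odd.
\end{lemma}

\begin{proof}
Take the vertex to be $0$. Test $\div(r^2\nabla\theta)=0$ with $\arctan(\theta)\phi(|X|)\chi(r/t)$, where $\phi\geq0$ has compact support, $\chi=0$ on $[0,1]$, and $\chi=1$ on $[2,\infty)$. On a cone $\nabla\theta\cdot\nabla|X|=0$, and the term containing $\chi'$ is $O(t)$ by \eqref{E:tube}. Hence $\nabla\theta=0$, and the constancy theorem gives the first claim. For the second, apply $(\CS3)$ to a circle about $\Gamma$.
\end{proof}

Condition $(\CS3)$ also forces $\Gamma\cap U\subset\spt\|V\|$. So under $(\CS1)$--$(\CS3)$, $2\Theta_V$ is an odd integer at every boundary point.

\section{Classes of Varifolds}\label{sec:classes}

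We do not yet know that $\CS$ is closed, so we work with its closure.

\begin{defn}
Let $\CV=\CV(U,g)$ consist of those $V$ which, on each ball $U'\Subset U$ centred on $\Gamma$, are limits of varifolds $V_j\in\CS(U',g_j)$ with $g_j\to g$ smoothly. Let $\CV_N$ consist of those $V\in\CV$ on Euclidean $\R^{n+1}$ with $\|V\|(B_R)\leq\frac N2\omega_nR^n$ for all $R$.
\end{defn}

Members of $\CV$ obey $(\CS1)$--$(\CS3)$. Both classes are closed under limits, dilations and translations along $\Gamma$.

\begin{defn}
The \textit{sectors} of an open book $\BC$ are the components of $\R^{n+1}\setminus\spt\|\BC\|$. A sector is \textit{flat} if it is a half-space. The \textit{level} of $\BC$ is the number of its flat sectors, which is $0$, $1$ or $2$.
\end{defn}

In level 1 we rotate so that the flat sector is $\{x_2>0\}$, and set $P_0:=\{x_2=0\}$. The rays are then $\pm e_1$ together with at least one ray in $\{x_2<0\}$. We call the latter \textit{free}. In level 0 all rays are called free. A standard cone has level 0 only if it has a single sheet.

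Let $\BC$ have level 0 or 1. We always take $\delta>0$ small depending on $n$, and such that $10\delta$ is smaller than $\min\{\gamma,|\pi-\gamma|\}$ for the angle $\gamma$ of each non-flat sector.

\begin{defn}
A point $X\in\spt\|V\|\setminus\Gamma$ is \textit{$\delta$-good} (with respect to $\BC$) if $X\in\reg(V)$ and one of the following holds:
\begin{enumerate}
\item[(i)] for some $i$, $x$ makes an angle $<\delta$ with $\mathbf{w}_i$, and $T_XV$ makes an angle $<\delta$ with the hyperplane containing $H_i$;
\item[(ii)] $\BC$ has level 1, $x_2>0$, and $T_XV$ makes an angle $<\delta$ with $P_0$.
\end{enumerate}
Otherwise $X$ is \textit{$\delta$-bad}. We say \textit{weakly $\delta$-good} if non-strict inequalities are allowed.
\end{defn}

Suppose $V_j\to V$ and $X\in\spt\|V\|\setminus\Gamma$. If $X$ is a limit of bad points then it is bad, by Theorem \ref{thm:int}. If all points of $V_j$ near $X$ are weakly good then so is $X$, by the interior estimates for minimal graphs.

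Given a ray $\mathbf{w}_i$, write $\xi:=x\cdot\mathbf{w}_i$ and let $z$ be a coordinate normal to $H_i$. Put $W_i:=\{|z|\leq\xi\tan2\delta\}$ if the ray is free, and $W_i:=\{\xi\geq0,\ x_2\geq-\xi\tan2\delta\}$ if it is not. The slanted faces of $W_i$ contain no weakly good points. Consider a simply connected domain in $\{\xi>0\}$ over which all points of $\spt\|V\|\cap W_i$ are weakly good. By path lifting, the part of $V$ in $W_i$ over this domain is a sum of minimal graphs $z=u(\xi,y)$ with $|Du|\leq\tan\delta$. We call these the \textit{sheets of $V$ along $\mathbf{w}_i$}, and count them with multiplicity.

An open book $\BC'$ is \textit{$\delta$-near} $\BC$ if each of its rays is within angle $\delta$ of a ray of $\BC$, and exactly $q_i$ of its sheets are within angle $\delta$ of each free ray $\mathbf{w}_i$. Our choice of $\delta$ immediately gives:

\begin{lemma}\label{lem:near}
Let $\BC'$ be $\delta$-near $\BC$. Then the level of $\BC'$ is at most that of $\BC$. If $\BC$ has level 1, then a flat sector of $\BC'$ must contain $e_2$ and have sides within $\delta$ of $\pm e_1$, and no ray of $\BC'$ near a free ray of $\BC$ is opposite to another ray of $\BC'$.
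\end{lemma}

\section{Density Gaps}\label{sec:gaps}

In this section $V$ obeys $(\CS1)$ and $(\CS2)$, and $0\in\spt\|V\|$. We use Fermi coordinates, so that $g(0,y)$ is the sum of $\ext x^2$ and a metric on $\Gamma$, and $g(0)$ is Euclidean. Fix a branch of $\theta$ on $\reg(V)$.

\begin{lemma}\label{lem:dini}
Near $0$, $\theta$ is bounded and $\beta^2|X|^{-n}$ is $\|V\|$-integrable.
\end{lemma}

\begin{proof}
If a ball $B$ has $2B\Subset U\setminus\Gamma$, then by monotonicity only finitely many components of $\reg(V)\cap2B$ meet $B$. So $\theta$ is locally bounded away from $\Gamma$, and
$$t(k,\rho):=\sup\{r(X):X\in\reg(V)\cap B_\rho,\ \theta(X)\geq k\}\to0\qquad\text{as }k\to\infty.$$
Let $f=0$ on $(-\infty,0]$, $f=\sin$ on $[0,\pi/2]$, and $f=1$ on $[\pi/2,\infty)$, so that $f''+f\geq0$. Suppose $t(k,\rho)\leq t$, and put $v:=rf(\theta-k)$. In $B_\rho$ we have $0\leq v\leq t\one_{\{r\leq t\}}$ and, by \eqref{E:theta}, $\Delta v\geq-C\one_{\{r\leq t\}}$. Apply the mean value inequality to $(v-\epsilon)^+$, which vanishes near $\Gamma$, and let $\epsilon\downarrow0$. For $X\in B_{\rho-\sqrt t}$, \eqref{E:tube} gives
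$$v(X)\leq Ct^{-n/2}\int_{B_{\sqrt t}(X)}v\ \ext\|V\|+C\int_0^{\sqrt t}\tau^{1-n}\|V\|(B_\tau(X)\cap\{r\leq t\})\ \ext\tau\leq Ct^{3/2}.$$
Hence $t(k+t^{1/4},\rho-\sqrt t)\leq Ct^{5/4}\leq t/2$ if $t$ is small. Iterating bounds $\theta$ from above in $B_{\rho/2}$. The lower bound is symmetric.

Next, a direct computation gives
$$\div(r^2\nabla|X|^{-n})=|X|^{-n-2}\Big(2n(\nu\cdot x)(\nu\cdot X)-n(n+2)\frac{r^2(\nu\cdot X)^2}{|X|^2}\Big)+O(|X|^{1-n}),$$
and $|\nu\cdot x|\leq Cr\beta$. Let $\phi$ be $|X|^{-n}$ times a cut-off function which equals $1$ on $B_\rho\setminus B_\sigma$ and is supported in $B_{2\rho}\setminus B_{\sigma/2}$. By \eqref{E:theta}, $\frac12\div(r^2\nabla\theta^2)=\beta^2+O(r)$. Multiply by $\phi$ and integrate by parts twice; by \eqref{E:tube} there is no contribution from $\Gamma$. The two cut-off annuli contribute $O(1)$, so
$$\int_{B_\rho\setminus B_\sigma}\frac{\beta^2}{|X|^n}\ \ext\|V\|\leq C+C\int_{B_\rho\setminus B_\sigma}\Big(\frac{\beta|\nu\cdot X|}{|X|^{n+1}}+\frac{|\nu\cdot X|^2}{|X|^{n+2}}\Big)\ext\|V\|$$
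with $C$ independent of $\sigma$. We conclude by Cauchy--Schwarz and Theorem \ref{thm:allard}(i).
\end{proof}

The lemma implies that the region where $V$ is not an angular graph is thin enough for a Hopf boundary point lemma to hold outside it. Condition \eqref{E:thin} below is the classical criterion for minimal thinness (cf.\ \cite{Gar}).

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take $p=0$. All tangent cones are open books by Lemma \ref{lem:cones}.

\textit{Step 1: angular graphs.} Call $X\in\spt\|V\|\setminus\Gamma$ \textit{rough} if it is singular or $\beta(X)\geq1/10$. By Theorem \ref{thm:int}, rough points obey $r=o(|y|)$ as $X\to0$. Rough points near $0$ also obey
\begin{equation}\label{E:rough}
\int_{B_{r(X)/2}(X)}\beta^2\ \ext\|V\|\geq c\,r(X)^n.
\end{equation}
Otherwise, rescaling by $r(X)$ gives a limit with $\beta=0$ in the corresponding ball. This limit consists there of disjoint pieces of half-hyperplanes, and smooth convergence contradicts roughness.

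Fix $\rho_1$ so small that rough points in $B_{4\rho_1}$ obey \eqref{E:rough} and $r\leq|y|/100$. Set
$$s(y):=\sup\{(r(X)-|y-y(X)|)^+:X\in B_{4\rho_1}\text{ rough}\},$$
with $\sup\emptyset=0$. Then $s$ is 1-Lipschitz, $s(y)\leq|y|/99$, and $s(y)=o(|y|)$. Write $Y=(r,y)$ and $\CR:=\{0<r<4s(y)\}$. The balls $B_{4r(X)}(Y(X))$, for $X$ rough, cover $\CR$. Vitali's lemma, \eqref{E:rough} and Lemma \ref{lem:dini} therefore give
\begin{equation}\label{E:thin}
\int_\CR|Y|^{-n}\ \ext Y<\infty.
\end{equation}
Over the contractible domain $\{|y|<2\rho_1,\ s(y)<r<2\rho_1\}$, the map $X\mapsto Y$ is a finite covering. Thus $V$ is there a sum of graphs $\theta=\theta_i(Y)$, any two of which are equal or disjoint. The $\theta_i$ are bounded, and $\mathbf{p}_i:=rD\theta_i$ obeys $|\mathbf{p}_i|\leq2\beta\leq1/5$. Along any sequence of scales producing a tangent cone, the rescaled $\theta_i$ subconverge locally uniformly in $\{r>0\}$ to the angles of its sheets. Finally,
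$$\omega:=\sum_i|\mathbf{p}_i|+|Y|^{1/2}+\one_\CR\qquad\text{obeys}\qquad\int\omega^2|Y|^{-n}\ \ext Y<\infty.$$

The area of an angular graph is $\int\CF(r,y,\theta,rD\theta)\,\ext Y$, where $\CF$ is smooth up to $r=0$. At $r=0$ it is independent of $\theta$, and at $Y=0$ it equals $\sqrt{1+|\mathbf{p}|^2}$. Each $\theta_i$ obeys
\begin{equation}\label{E:EL}
\int r\CF_{\mathbf{p}}\cdot D\zeta+\CF_\theta\zeta=0,\qquad\CF_{\mathbf{p}}=\mathbf{p}_i+O(\omega^2),
\end{equation}
for compactly supported $\zeta$, and $\CF_\theta,\CF_{\theta\theta},\CF_{\theta\mathbf{p}}$ are all $O(r)$.

On $\{r>2s\}$ put $t:=\min\{r,2(r-2s)\}$, $\chi:=t/r$ and $Z:=(t,y)$. The map $Y\mapsto Z$ is bi-Lipschitz onto a half-space and is the identity off $\CR$. Also $r|D\chi|\leq C\one_\CR$. For $0<\sigma<\rho\leq\rho_1$ let
$$\phi_{\sigma}:=(\max\{|Z|,\sigma\}^{-n}-\rho^{-n})^+,\qquad\bar v(\rho):=\rho^{-n-1}\int_{\{|Z|=\rho\}}t^2v,$$
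where the last integral is taken in the $Z$ variables. Polar coordinates in $Z$ give
\begin{equation}\label{E:mean}
\int t^2Dv\cdot D\phi_\sigma\ \ext Y=n(\bar v(\sigma)-\bar v(\rho))+O\Big(\int_\CR t^2|Dv||D\phi_\sigma|\Big).
\end{equation}

\textit{Step 2: uniqueness.} Take $\zeta=\chi^2\phi_\sigma$ in \eqref{E:EL}. This is allowed, since a further cut-off on $\{t<\epsilon\}$ produces an error $O(\epsilon)$. With \eqref{E:mean} we get
$$|\bar\theta_i(\sigma)-\bar\theta_i(\rho)|\leq C\int_{\{|Z|<\rho\}}\omega^2|Z|^{-n}.$$
Hence $\bar\theta_i(\rho)$ converges as $\rho\downarrow0$, and the tangent cone is unique.

\textit{Step 3: sheets with the same limit coincide.} Suppose two distinct sheets have the same limiting half-hyperplane. After relabelling and adding a multiple of $2\pi$, their difference $d=\theta_2-\theta_1$ is positive and bounded, and its rescalings tend to $0$ locally uniformly. So $v:=-\log d$ obeys $\bar v(\sigma)\to\infty$ as $\sigma\downarrow0$, by Fatou's lemma.

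Subtracting the equations \eqref{E:EL} gives
$$\int r^2(aDd+bd)\cdot D\zeta+(r^2b\cdot Dd+rcd)\zeta=0,$$
where $b,c$ are bounded and $a$ is symmetric with $a\geq\frac12I$ and $|a-I|\leq C\omega$. Take $\zeta=\chi^2\phi/d$, where $\phi\geq0$ is Lipschitz, is supported in $\{|Z|\leq\rho_1\}$, and vanishes near $t=0$. Then
\begin{equation}\label{E:log}
\int t^2\phi\,aDv\cdot Dv+\int t^2aDv\cdot D\phi\leq C\int\big(t|Dv|\omega\phi+t\phi+t^2|D\phi|\big).
\end{equation}
First let $\phi$ be the square of a fixed cut-off function times the square of a cut-off at $t\sim\epsilon$. Letting $\epsilon\downarrow0$ shows that $t^2|Dv|^2$ is integrable on $\{|Z|<\rho_1/2\}$. By Hardy's inequality so is $v^2$, and we may fix $\rho<\rho_1/2$ with $\bar v(\rho)$ finite. It also follows that \eqref{E:log} holds for $\phi=\phi_\sigma$.

Now $t|D\phi_\sigma|\leq C(\phi_\sigma+\rho^{-n})$, so \eqref{E:mean} and \eqref{E:log} give
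$$\frac12\int t^2|Dv|^2\phi_\sigma+n(\bar v(\sigma)-\bar v(\rho))\leq C+C\int_{\{|Z|<\rho\}}t|Dv|\,\omega\,(\phi_\sigma+\rho^{-n}).$$
Since $\int\omega^2\phi_\sigma$ is bounded independently of $\sigma$, Cauchy--Schwarz bounds $\bar v(\sigma)$ from above. This is a contradiction. So the $q_i$ sheets asymptotic to $H_i$ form one sheet of multiplicity $q_i$, which proves the last assertion of the theorem.
\end{proof}

Parity now excludes density gaps at level 2.

\begin{lemma}\label{lem:gaps}
Let $V$ obey $(\CS1)$--$(\CS3)$, and suppose its tangent cone $q_+|H_+|+q_-|H_-|$ at $p\in\Gamma$ has level 2. Then $q_+\neq q_-$, and near $p$ we have $V=q_+|M_+|+q_-|M_-|$ for smooth hypersurfaces $M_\pm$ with boundary $\Gamma$.
\end{lemma}

\begin{proof}
Since $q_++q_-$ is odd, $q_+\neq q_-$. Write $V=\sum_qqV_q$, where $V_q$ is the multiplicity one varifold of the set where $V$ has multiplicity $q$. The sum is finite near $p$, and each $V_q$ is stationary away from $\Gamma$. By Theorem \ref{thm:C}, $V_{q_+}$ and $V_{q_-}$ have density $1/2$ at $p$, and all other $V_q$ have density $0$. Now apply Theorem \ref{thm:allard}(i) and (ii).
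\end{proof}

\section{Separation near Cones of Level 0 and 1}\label{sec:separation}

Throughout this section and the next we fix $N\geq1$ and make the inductive hypothesis
\begin{equation}\label{E:H}\tag{H}
\text{every }V\in\CV\text{ is regular at each }p\in\Gamma\text{ with }2\Theta_V(p)<N.
\end{equation}
If $V\in\CV_N$ has a boundary point of density $N/2$, then it is a cone about that point. So by Lemma \ref{lem:cones},
\begin{equation}\label{E:dichotomy}
\text{each }V\in\CV_N\text{ is an open book or is regular at every point of }\Gamma.
\end{equation}

\begin{theorem}\label{thm:sep}
Let $\BC\in\CV_N$ be an open book of level 0 or 1. Suppose $V_j\in\CV(B_1,g_j)$, the $g_j$ converge smoothly to the Euclidean metric, and $V_j\to\BC$. Then for large $j$:
\begin{enumerate}
\item[(a)] $V_j$ has no $\delta$-bad points in $B_{1/2}$;
\item[(b)] $\BC$ is standard, and in level 1 the part of $V_j$ outside the wedge $W_i$ of the free ray is stationary in $B_{1/4}$.
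\end{enumerate}
\end{theorem}

The arguments of Sections \ref{sec:separation} and \ref{sec:liouville} are carried out first for level 0, and only cones of level 0 are then needed in the lemmas. They are then carried out for level 1, where we may use the level 0 case of (b):
\begin{equation}\label{E:level0}
\text{every open book of level 0 in }\CV_N\text{ has exactly one sheet.}
\end{equation}

\begin{defn}
Let $\CE(\BC,\delta)$ be the set of $V\in\CV_N$ such that:
\begin{enumerate}
\item[(i)] all points of $\spt\|V\|$ with $r>2$ are weakly $\delta$-good, and there are $q_i$ sheets along each free ray $\mathbf{w}_i$ over $\{\xi>2\}$;
\item[(ii)] every point of $\spt\|V\|$ in a non-flat sector of $\BC$ is within distance $2$ of $\spt\|\BC\|$.
\end{enumerate}
We say $V$ is \textit{trivial over $\BC$} if it is a sum of half-hyperplanes of $\BC$ and of hyperplanes lying in the flat sector of $\BC$.
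\end{defn}

A varifold which is trivial over $\BC$ has no $\delta$-bad points for any $\delta$. The class $\CE(\BC,\delta)$ is closed under limits and translations along $\Gamma$.

\begin{lemma}\label{lem:infinity}
If $V\in\CE(\BC,\delta)$, then either $V$ is a single half-hyperplane of $\BC$, or each tangent cone at infinity $\BC'$ has the same support as $\BC$. In level 0, $\BC'=\BC$.
\end{lemma}

\begin{proof}
The cone $\BC'$ is $\delta$-near $\BC$ and misses the non-flat sectors of $\BC$. This settles level 0. In level 1, if $\BC'$ has a flat sector, then by Lemma \ref{lem:near} it is $\{x_2>0\}$, and the supports agree. Otherwise $\BC'$ has one sheet by \eqref{E:level0}, and $V=\BC'$ by monotonicity.
\end{proof}

\begin{lemma}\label{lem:pick}
In the setting of Theorem \ref{thm:sep}, suppose each $V_j$ has a $\delta$-bad point $X_j\in B_{1/2}$. Then suitable rescalings of $V_j$ about points of $\Gamma$ subconverge to a varifold in $\CE(\BC,\delta)$ which has a $\delta$-bad point.
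\end{lemma}

\begin{proof}
The supremum $t_j$ of $r$ over bad points in $\overline B_{7/8}$ tends to $0$ by Theorem \ref{thm:int}. Put $\epsilon_j:=\sqrt{t_j}$, and let $Z_j$ maximise $r-\epsilon_j|y-y(X_j)|^2$ among these bad points. The maximum is positive, so $|y(Z_j)-y(X_j)|^2\leq\epsilon_j$. Put $s_j:=r(Z_j)$ and translate so that $y(Z_j)=0$. Maximality gives
\begin{equation}\label{E:parabola}
r\leq2s_j+2\epsilon_j|y|^2\qquad\text{at all bad points with }r,|y|\leq1/8.
\end{equation}

Fix a side of a non-flat sector, with coordinates $(\xi,z,y)$ such that $z$ increases into the sector. On the compact set $\spt\|V_j\|\cap\{0\leq z\leq\xi\tan2\delta\}\cap\{r,|y|\leq1/8\}$ consider
$$\Phi:=z-a_j\big(|y|^2+2n(\xi-\xi^2)\big).$$
Here $a_j\downarrow0$ so slowly that $\epsilon_j$, the supremum of $z$ on this set, and the $C^1$ distance from $g_j$ to the Euclidean metric are all $o(a_j)$. At good points $\Delta|y|^2\leq2n-2+o(1)$ and $\Delta\xi^2\geq1$, while $\Delta z$ and $\Delta\xi$ are $o(a_j)$. So $\Delta\Phi>0$ there. We have $\Phi\leq0$ where $z=0$, $r=1/8$ or $|y|=1/8$. At bad points, which include those on the face $z=\xi\tan2\delta$, \eqref{E:parabola} gives $\Phi\leq2s_j$. By the maximum principle, $\Phi\leq2s_j$ everywhere.

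Dilate by $s_j^{-1}$ and pass to a limit, which lies in $\CV_N$ by monotonicity. Condition (i) follows from \eqref{E:parabola}, since the number of sheets along a free ray is constant over $\{\xi>2s_j+2\epsilon_j|y|^2\}$. Condition (ii) follows from (i) and the bound on $\Phi$. The limit of $Z_j/s_j$ is a bad point.
\end{proof}

The following Liouville theorem is proved in Section \ref{sec:liouville}.

\begin{theorem}\label{thm:liouville}
Every $V\in\CE(\BC,\delta/2)$ is trivial over $\BC$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Part (a) follows from Lemma \ref{lem:pick}, applied with $\delta/2$, and Theorem \ref{thm:liouville}.

For (b) we may assume $V_j\in\CS$. Indeed, the conclusion then holds for all members of $\CS$ sufficiently close to $\BC$, and it passes to limits. Fix $j$ large. By (a), over $\{0<\xi<1/3,\ |y|<1/3\}$ the varifold $V_j$ has $q_i$ Lipschitz sheets along each ray $\mathbf{w}_i$. Sheets along free rays vanish on $\Gamma$. In level 1, a sheet along $\pm e_1$ has $x_2\geq0$ at $x_1=0$, and wherever this height is positive it continues as a sheet along $\mp e_1$.

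So at each $p\in\Gamma\cap B_{1/4}$ the tangent cone $\BC_p$ of $V_j$ is $\delta$-near $\BC$ and has at most $N$ sheets. In level 1, the numbers $q_\pm(p)$ of its sheets near $\pm e_1$ obey
\begin{equation}\label{E:difference}
q_+(p)-q_-(p)=q_+-q_-,
\end{equation}
where $q_\pm$ are the multiplicities of $\pm e_1$ in $\BC$.

The closure of each sheet meets $\Gamma$ in a closed set. The relative boundaries of these finitely many sets are nowhere dense, so we may choose $p_0$ outside all of them. Near $p_0$ each sheet either avoids $\Gamma$ or has boundary $\Gamma$. In the latter case it has density $1/2$ by Lemma \ref{lem:cones}, and so is smooth up to $\Gamma$. Thus $p_0$ is a classical boundary point, and $\BC_{p_0}$ is standard by $(\CS4)$.

In level 0, Lemma \ref{lem:near} shows that $\BC_{p_0}$, and hence $\BC$, has one sheet. In level 1, it shows that $\BC$ has exactly one free sheet and that $q_+(p_0)=q_-(p_0)$. So $\BC$ is standard by \eqref{E:difference}.

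We have now shown that every open book in $\CV_N$ of level at most that of $\BC$ is standard. This applies to each $\BC_p$. In level 1 it follows that the part $V''$ of $V_j$ outside the free wedge has a multiple of a hyperplane, or zero, as its tangent cone at every $p$. Blowing up at Lebesgue points of the bounded density of $\delta V''$ on $\Gamma$, we find that this density vanishes.
\end{proof}

\section{The Liouville Theorem}\label{sec:liouville}

In this section the metric is Euclidean.

\subsection{A Defect Measure}
Let $\nu^\Gamma$ be the projection of $\nu$ onto $\Gamma$. The function $|\nu^\Gamma|$ is a constant multiple of the average of $|\nu\cdot e|$ over unit vectors $e\in\Gamma$, and each $\nu\cdot e$ is a Jacobi field. Hence
$$\mu_V:=(\Delta+|A|^2)|\nu^\Gamma|,$$
counted with multiplicity, is a non-negative measure on $\reg(V)$. If $V_j\to V$, then $\mu_{V_j}\to\mu_V$ near each point of $\reg(V)$. Put $F(R):=\int_{B_R}|\nu^\Gamma|^2\,\ext\|V\|$.

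Testing stability with the modulus of a translation field is a familiar device (see \cite{SS, SZ}). What matters here is that $\nu^\Gamma$ vanishes on $\Gamma$.

\begin{lemma}\label{lem:stability}
If $V\in\CV_N$ is regular along $\Gamma$, and $\eta\geq0$ is Lipschitz with compact support in $B_R\setminus\Gamma$, then
$$2\int\eta\ \ext\mu_V\leq CR^{-2}F(2R)+\int|\nabla\eta|^2\ \ext\|V\|.$$
\end{lemma}

\begin{proof}
Write $f=|\nu^\Gamma|$, and let $\mathcal{Q}$ be the stability form. Let $\phi$ be a cut-off function equal to $1$ on $B_R$ and supported in $B_{2R}$. Near $\Gamma$ the sheets in \eqref{E:regular} are smooth, and $f=0$ wherever they meet $\Gamma$, because the tangent cones there are open books. So $(f-\epsilon)^+\phi$ is supported away from $\Gamma$ and converges to $f\phi$ in $W^{1,2}$.

Stability therefore gives $\mathcal{Q}(f\phi+\eta,f\phi+\eta)\geq0$. Testing $\mu_V\geq0$ with $(f-\epsilon)^+\phi^2$ gives $\mathcal{Q}(f\phi,f\phi)\leq\int f^2|\nabla\phi|^2$. Finally, $\mathcal{Q}(f\phi,\eta)=-\int\eta\,\ext\mu_V$.
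\end{proof}

\begin{lemma}\label{lem:zero}
Let $V\in\CV_N$ have a tangent cone at infinity $\BC$ of level 0 or 1. Then $V$ is trivial over $\BC$ if either \textnormal{(i)} $V$ misses the non-flat sectors of $\BC$, or \textnormal{(ii)} $\mu_V=0$.
\end{lemma}

\begin{proof}
(i) In level 0 this is the constancy theorem. In level 1 we may assume, by \eqref{E:dichotomy}, that $V$ is regular along $\Gamma$. By the constancy theorem $V$ contains each free half-hyperplane $H$ of $\BC$. If a sheet $S$ in \eqref{E:regular} contained an open piece of $H$, then unique continuation would put $-H$ in $\spt\|V\|$, and so in $\spt\|\BC\|$, which is impossible. Hence $H=M$ near every boundary point. So $V-|H|$ is stationary and is supported in $\{x_2\geq0\}$.

By the maximum principle, any sheet $S$ through a point of $\Gamma$ is part of $P_0$. After removing a multiple of $|P_0|$, we are left with a stable varifold whose support is disjoint from $\Gamma$ and whose blow-down lies in $P_0$. Theorem \ref{thm:int} applies to it in all of $\R^{n+1}$. So in large balls it is a sum of graphs whose gradients tend to $0$, and therefore it is a sum of hyperplanes parallel to $P_0$.

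(ii) Suppose $V$ is not trivial. By (i) it has a $\delta$-bad point for some small $\delta$. Apply Lemma \ref{lem:pick} to its blow-downs. We obtain $V'\in\CE(\BC,\delta)$ which has $\mu_{V'}=0$ and is not trivial. By Lemma \ref{lem:infinity} and (i), $V'$ meets a half-hyperplane $\{\theta=\theta_0\}$ inside a non-flat sector. The supremum $r_0$ of $r$ on this intersection is finite. Translating along $\Gamma$ and taking a limit, we obtain $W\in\CE(\BC,\delta)$ with $\mu_W=0$, whose support contains a point $X_0$ with $(r,\theta)=(r_0,\theta_0)$.

Since $V'$ misses $\{\theta=\theta_0,\ r>r_0\}$, no loop in $\reg(V')$ links the axis $X_0+\Gamma$. As in Lemma \ref{lem:limits}, this property passes to $W$ and to its tangent cones at $X_0$. By Lemma \ref{lem:cones} these are open books with axis parallel to $\Gamma$, and by Theorem \ref{thm:int} they are hyperplanes. So $X_0\in\reg(W)$ and $\nu^\Gamma(X_0)=0$.

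As $|\nu^\Gamma|$ is a non-negative Jacobi field, it vanishes on the component of $\reg(W)$ through $X_0$. The closure of this component is therefore a half-hyperplane bounded by $\Gamma$, or a hyperplane $\Pi$ disjoint from $\Gamma$. The first case contradicts condition (ii) in the definition of $\CE(\BC,\delta)$.

In the second case, every other component of $\reg(W)$ lies on one side of $\Pi$. Those on the side away from $\Gamma$ are stationary in $\R^{n+1}$. They blow down to a stationary cone in a half-space, which must lie in the bounding hyperplane. Thus each tangent cone at infinity of $W$ has a flat sector containing $\{\theta=\theta_0\}$. This contradicts Lemma \ref{lem:infinity}.
\end{proof}

\subsection{The Size of the Bad Set}
Let $V\in\CE(\BC,\delta/2)$. If $V$ is an open book, it is trivial by Lemma \ref{lem:infinity}. So for the rest of the section we assume that it is not, and hence that it is regular along $\Gamma$. Define
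$$s(y):=\sup\{(r(X)-|y-y(X)|)^+:X\text{ is }\delta\text{-bad}\},\qquad E:=\{s>0\},\qquad\sigma(R):=\CH^{n-1}(E\cap B_R).$$
Then $s$ is 1-Lipschitz, $0\leq s\leq2$, and all points with $r>s(y)$ are good. Call $y\in E$ a \textit{peak} if there is a bad point $X$ with $y(X)=y$ and $r(X)=s(y)$. For $y\in E$ the supremum defining $s(y)$ is attained, and a maximiser lies over a peak. So the balls $B_{s(y)}(y)$ centred at peaks cover $E$.

Put $K:=4/\sin\delta$ and $D:=\{\xi>Ks(y)\}$. There are at most $N$ sheets over $D$, and they extend smoothly to $\{\xi>s(y)\}$. Let $\CU$ be the family of their graphing functions, with $z$ increasing into an adjacent non-flat sector. A free sheet thus appears twice, with opposite signs. Each $u\in\CU$ obeys $u\leq\min\{2,\xi\tan\delta\}$. Set
$$I(R):=\sum_{u\in\CU}\int_{D\cap B_R}u^+,\qquad J_u(y):=\one_{\{u>0\}}\frac{D_\xi u-K|D_yu|}{\sqrt{1+|Du|^2}}\bigg|_{(Ks(y),y)}\quad(y\in E).$$
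The function $J_u$ is a lower bound for the inward flux of $u^+$ through $\partial D$. For smooth compactly supported $\psi(\xi,y)\geq0$ we have
\begin{equation}\label{E:green}
\int_EJ_u\psi\ \ext y\leq\int_{\textnormal{graph}(u|_D)}u^+\Delta\psi\ \ext\CH^n+C\int_E|D\psi|\ \ext y,
\end{equation}
where the integrands over $E$ are evaluated at $(Ks(y),y)$. To see this, apply Green's identity on the graph to $\psi$ and $f(u)$, where $f$ is a smooth convex approximation of the positive part which vanishes on a neighbourhood of $(-\infty,0]$. The function $f(u)$ is subharmonic and vanishes near $\xi=0$.

For $\Lambda>1$, call $y\in E$ \textit{calm} if, with $s=s(y)$,
$$\mu_V\big(B_{\Lambda s}(0,y)\cap\{r>s/\Lambda\}\big)\leq s^{n-2}/\Lambda.$$

\begin{lemma}\label{lem:calm}
For each $\epsilon>0$ there is $\Lambda$ with the following properties. If $y$ is calm, then $J_u(y)\geq-\epsilon$ for all $u\in\CU$. If $y$ is a calm peak, then $\max_uJ_u\geq\frac12\sin\delta$ on $B_{s(y)/2}(y)$.
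\end{lemma}

\begin{proof}
Otherwise take counterexamples $y_k$ with $\Lambda=k$, and rescale by $s(y_k)$ about $(0,y_k)$. A limit $W\in\CV_N$ has $\mu_W=0$, and all its points with $r>1+|y|$ are weakly good. A tangent cone at infinity $\BC'$ of $W$ is $\delta$-near $\BC$, and $W$ is trivial over $\BC'$ by Lemma \ref{lem:zero}. In particular the convergence is smooth away from $\Gamma$. By Lemma \ref{lem:near}, the hyperplanes in $W$ have the form $x_2=h+\tau x_1$ with $h>0$ and $|\tau|\leq\tan\delta$.

Thus every finite limit of functions in $\CU$ has the form $a\xi-b$ with $b\geq0$. If such a function is non-negative at $\xi=K$, then $a\geq0$. This proves the first assertion.

If the $y_k$ are peaks, then $W$ has a bad point with $r=1$. We claim that some limit function is $\xi\tan\delta-b$ with $0\leq b\leq1/\cos\delta$. Such a function is positive for $\xi\geq K/2$, so the claim gives the second assertion.

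If the bad point lies on a hyperplane of $W$, then $|\tau|=\tan\delta$, as otherwise the whole hyperplane would be good. Its descending half gives the claim. If the bad point lies on a half-hyperplane, then this makes an angle of exactly $\delta$ with a ray of $\BC$. We are done unless it lies in the flat sector of $\BC$. In that case the tangent cone of $W$ at $0$ is $\delta$-near $\BC$ and has at least two sheets. By \eqref{E:level0} and Lemma \ref{lem:near} it has a flat sector, one side of which is our half-hyperplane. The opposite side gives the claim.
\end{proof}

\begin{lemma}\label{lem:sigma}
If $d\leq n-2$ and $F(R)+I(R)=O(R^{d+2})$ as $R\to\infty$, then $\sigma(R)=O(R^d)$.
\end{lemma}

\begin{proof}
Take $\epsilon,\Lambda$ as in Lemma \ref{lem:calm}, and let $R$ be large. Let $E_1$ be the union of the balls $B_{s(y)}(y)$ over non-calm $y$. By Vitali's lemma there are non-calm $y_k$ such that the balls $B_{2\Lambda s_k}(0,y_k)\subset B_{4R}$, with $s_k=s(y_k)$, are disjoint and their five-fold enlargements cover $E_1\cap B_{3R}$.

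Choose $\eta_k\geq0$ supported in the $k$th ball minus $\Gamma$, equal to $1$ on the set in the definition of calmness, and with $\int|\nabla\eta_k|^2\leq C_\Lambda s_k^{n-2}$. Apply Lemma \ref{lem:stability} to finite sums $\tau\sum\eta_k$, with $\tau=\tau(\Lambda)>0$ small. This gives $\sum s_k^{n-2}\leq C_\Lambda R^{-2}F(8R)$. Since $s_k\leq2$,
\begin{equation}\label{E:noncalm}
\CH^{n-1}(E_1\cap B_{3R})\leq C_\Lambda R^{-2}F(8R).
\end{equation}

Let $E_2$ be the union of the balls $B_{s(y)/2}(y)$ over calm peaks. Applying Vitali's lemma to the peaks gives $\sigma(R)\leq C\CH^{n-1}((E_1\cup E_2)\cap B_{R+4})$. By Lemma \ref{lem:calm},
$$\sum_uJ_u\geq\tfrac12\sin\delta\cdot\one_{E_2}-2N\epsilon-C\one_{E_1}\qquad\text{on }E.$$
Use \eqref{E:green} with a cut-off function equal to $1$ on $B_{2R}$ and supported in $B_{3R}$. Together with \eqref{E:noncalm}, this gives
$$\sigma(R)\leq C(\epsilon+R^{-1})\sigma(3R)+C_\Lambda R^{-2}\big(F(8R)+I(3R)\big),$$
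where $C$ is independent of $\epsilon$. Fix $\epsilon$ so that the first coefficient is at most $3^{-n}$ for large $R$. Since $\sigma(R)\leq CR^{n-1}$, iteration proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:liouville}}
Trivially $F+I=O(R^n)$, so $\sigma=O(R^{n-2})$. In particular $E\neq\Gamma$. At any $y\notin E$, the tangent cone of $V$ is $\delta$-near $\BC$, because $s(y')\leq|y'-y|$.

In level 0, the density at such a point equals the density of $V$ at infinity, by Lemma \ref{lem:infinity}. Then $V$ is a cone, and so an open book, contrary to assumption.

Now let $\BC$ have level 1. Since $V$ is regular at each $y\notin E$, Lemma \ref{lem:near} shows that there is exactly one free sheet, and that it is the sheet $M$ of \eqref{E:regular}. Suppose that $\sigma(R)=O(R^d)$ for some $d\in[0,n-2]$. We will show that
\begin{equation}\label{E:gain}
I(R)=O(R^{d+3/2}),\qquad F(R)=O(R^{d+1}).
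\end{equation}

\textit{Step 1: the bound on $I$.} Let
$$\psi:=(1+\xi)^{1/2}\big(R^2+(1+\xi)^2+|y|^2\big)^{-(n-1)/2}.$$
On $\{\xi\geq0\}$ its Euclidean Laplacian is at most $-\frac14(1+\xi)^{-2}\psi$, and $|D^2\psi|\leq C(n)(1+\xi)^{-2}\psi$. As $\delta$ is small, $\Delta\psi\leq-\frac18(1+\xi)^{-2}\psi$ on each of our minimal graphs. Cutting $\psi$ off at radius $T$ produces an error $O(T^{-1/2})$ in \eqref{E:green}, since $u^+\leq2$. Using $J_u\geq-C$ and letting $T\to\infty$, we find
$$R^{-3/2}R^{1-n}I(R)\leq C\int_E(R+|y|)^{1-n}\ \ext y\leq CR^{d+1-n}.$$

\textit{Step 2: gluing the sheets.} Let $h_1^\pm\geq h_2^\pm\geq\cdots$ be the heights $x_2$ of the sheets over $D^\pm:=\{\pm x_1>Ks(y)\}$. Fix $y\notin E$. As $x_1\to0$, each sheet tends either to a regular point with $x_2>0$, or to $(0,y)$, where it agrees with the sheet $S$ of \eqref{E:regular}. So the two lists have the same length, and $h_k^+$ and $h_k^-$ agree to first order at $(0,y)$.

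Now fix $y\in E$ and put $\ell:=Ks(y)$. Both values $h_k^\pm(\pm\ell,y)$ are at least $-\ell$. Suppose the larger one exceeds $2\ell$. Then the top $k$ sheets on that side continue across $\{|x_1|\leq\ell\}$ in the slice through $y$, with slope at most $\tan\delta$, since they remain in the good region. In either case the two values differ by at most $3\ell$.

Hence $h_k^\pm$ are the restrictions of a single Lipschitz function $h$ on $\R^n$. The same holds for the free sheet and its odd reflection in $\xi$. Write $\mathbf{a}(\mathbf{p}):=\mathbf{p}/\sqrt{1+|\mathbf{p}|^2}$, and integrate the minimal surface equation by parts on $D^\pm$. The boundary terms cancel at almost every $y\notin E$, since $Ds=0$ there. Over $E$ we use $|\zeta(x_1,y)|\leq\int_\R|D\zeta(\cdot,y)|$. For each of the functions $h$ we obtain
\begin{equation}\label{E:weak}
\Big|\int_{\R^n}\mathbf{a}(Dh)\cdot D\zeta\Big|\leq C\int_{\R\times E}|D\zeta|\leq C(R\sigma(R))^{1/2}\|D\zeta\|_{L^2}\qquad\text{for }\zeta\in W^{1,2}_0(B_R).
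\end{equation}

\textit{Step 3: the bound on $F$.} Modify $\mathbf{a}$ outside a ball containing the range of $Dh$, so that it becomes the gradient of a uniformly convex function with bounded Hessian. Let $v$ solve $\div\,\mathbf{a}(Dv)=0$ in $B_R$ with $v=h$ on $\partial B_R$. By \eqref{E:weak}, $\int_{B_R}|Dh-Dv|^2\leq CR\sigma(R)$.

Let $(Dh)_R$ be the mean of $Dh$ over $B_R$, and put $\Phi(R)^2:=R^{-n}\int_{B_R}|Dh-(Dh)_R|^2$. The De Giorgi--Nash estimate for $Dv$ provides $\lambda\in(0,1)$ with
\begin{equation}\label{E:campanato}
\Phi(\lambda R)\leq\tfrac12\Phi(R)+C(R^{1-n}\sigma(R))^{1/2}.
\end{equation}
As $\Phi$ is bounded, iterating from infinity gives $\Phi(R)=O(R^{(d+1-n)/2})$. The exponent is negative, so $(Dh)_R$ converges at the same rate as $R\to\infty$. Its limit is $0$, because $h$ is sublinear by Lemma \ref{lem:infinity}. Therefore $\int_{B_R}|Dh|^2=O(R^{d+1})$, which bounds the contribution of the sheets to $F(R)$.

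Up to a null set, the rest of $V$ lies over $E$. The part of it in $B_R$ with $r\leq2Ks(y)$ has mass at most $C\sigma(R+1)$. This follows by covering $E$ with the balls $B_{s(y)/10}(y)$ and using $s\leq2$. At the remaining points, $|x_1|\leq Ks(y)<x_2$. These points are good and continue within their slices to sheets over $D^+$. So at most $N$ of them lie over each $(x_1,y)$, and their mass in $B_R$ is at most $C\sigma(R)$. This proves \eqref{E:gain}.

\textit{Step 4: conclusion.} By \eqref{E:gain} and Lemma \ref{lem:sigma}, $\sigma(R)=O(R^{d-1/2})$. After finitely many repetitions the exponent is negative, and so the open set $E$ is empty. Now \eqref{E:campanato} gives $\Phi\equiv0$. Each $h$ is then affine and sublinear, and hence constant. Thus $V$ is trivial over $\BC$.\qed

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We prove the theorem for all $V\in\CV$, by induction on $N=2\Theta_V(p)$. Hypothesis \eqref{E:H} is vacuous for $N=1$. Assume \eqref{E:H}, and let $\BC$ be the tangent cone of $V$ at a point $p$ with $2\Theta_V(p)=N$.

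If $\BC$ has level 0, then $N=1$ by Theorem \ref{thm:sep}, and Theorem \ref{thm:allard}(ii) applies.

If $\BC$ has level 1, apply Theorem \ref{thm:sep} to the rescalings of $V$. Then $\BC=|H|+Q|P_0|$, and near $p$ we have $V=V'+V''$. Here $V'$ has tangent cone $|H|$, $V''$ is stationary with tangent cone $Q|P_0|$, and their supports meet only in $\Gamma$. Both obey $(\CS1)$ and $(\CS2)$. By Theorem \ref{thm:allard}(ii), $V'=|M|$. By Theorem \ref{thm:C} and Theorem \ref{thm:allard}(i), $V''$ has multiplicity $Q$ almost everywhere near $p$. Applying Theorem \ref{thm:allard}(iii) to $Q^{-1}V''$ gives $V''=Q|S|$.

If $\BC$ has level 2, Lemma \ref{lem:gaps} gives $V=q_+|M_+|+q_-|M_-|$ near $p$, with $q_+>q_-\geq1$ say. Suppose that the tangent cones at all nearby boundary points are standard. Then $q_+=q_-+1$, and $M_+$ and $M_-$ have opposite conormals along $\Gamma$. So $S:=M_+\cup M_-$ is a stationary $C^1$ hypersurface, and hence is smooth. This gives \eqref{E:regular} with $M=M_+\subset S$.

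When $V\in\CS$, the supposition holds by $(\CS4)$. Thus members of $\CS$ are regular at all boundary points with $2\Theta\leq N$. Now consider any open book of level 2 in $\CV_N$, with multiplicities $q_\pm$. It is a limit of varifolds $V_j\in\CS$. For large $j$, these have $2\Theta\leq N$ on $\Gamma\cap B_1$, by monotonicity and integrality of $2\Theta$. So they are regular there, and $\|\delta V_j\|$ is the volume measure of $\Gamma$. In the limit $|q_+-q_-|\leq1$, and by parity the book is standard.

Together with Theorem \ref{thm:sep}, this shows that all open books in $\CV_N$ are standard. So the supposition holds for every $V\in\CV$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:int}, \eqref{E:tube} and Lemma \ref{lem:limits}, a subsequence converges to some $V\in\CV$ obeying $(\CS1)$--$(\CS3)$. We have just shown that $V$ is regular at every boundary point. So all its boundary tangent cones are standard, and $(\CS4)$ holds.

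Now let $V$ be a limit of smooth oriented hypersurfaces $M_j$ of index at most $k$. We localise the index in the usual way (cf.\ \cite{Sha}). No $M_j$ is unstable in $k+1$ disjoint open sets. So along a subsequence, all but at most $k$ points have a neighbourhood in which the $M_j$ are eventually stable. Near such points, Theorem \ref{thm:int} or the first part of the theorem applies.

Let $p\in\Gamma$ be one of the exceptional points. Then $V$ is stable in $B_\rho(p)\setminus\Gamma$ for some $\rho>0$. Otherwise there would be destabilising functions in $k+1$ disjoint annuli about $p$, and these would lift to $M_j$ by smooth convergence. So $(\CS1)$ holds near $p$, and so do $(\CS2)$ and $(\CS3)$, by the proof of Lemma \ref{lem:limits}. If $p$ is a classical boundary point, its tangent cone is a limit of the standard cones at neighbouring points, and is therefore standard. Hence $V\in\CS$ near $p$, and Theorem \ref{thm:A} applies.
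\end{proof}

\end{document}
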